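\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\U}{\mathcal U}
\newcommand{\C}{\mathcal C}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Homeomorphisms of homology manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $\alpha$--approximation theorem for closed ENR homology manifolds of dimension at least $6$ with the disjoint disks property, whether or not they are resolvable. The main step is a geometric squeezing theorem, in which the controlled kernel of a homotopy equivalence is embedded in the source and pushed along an interval. It follows that cell-like maps between such spaces are uniform limits of homeomorphisms and that the connected ones are homogeneous, as conjectured by Bryant, Ferry, Mio and Weinberger.
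\end{abstract}

\maketitle

\section{Introduction}

Our aim is to construct homeomorphisms between homology manifolds that need not be locally Euclidean at any point.

Controlled surgery, whose algebra is set out in Ranicki--Yamasaki \cite{RY-L}, gives the obstruction to resolving a homology manifold by a topological manifold (see Quinn \cite{Q2}). Bryant, Ferry, Mio and Weinberger \cite{BFMW} used it to build non-resolvable examples in every dimension $n\ge6$. Surgery compares these spaces only up to $s$--cobordism. It was conjectured in \cite{BFMW0} that those with the disjoint disks property (DDP) nevertheless behave like manifolds: the connected ones should be homogeneous, and a cell-like map between two of them should be a uniform limit of homeomorphisms. Quinn \cite[Problem 9.1]{Q3} asked whether they satisfy the $\alpha$--approximation theorem.

We prove these three statements for all closed DDP homology manifolds of dimension $n\ge6$ (Corollary~\ref{alpha} and Theorem~\ref{homog}). They are special cases of Theorem~\ref{main}, which says the following. \emph{Given $n\ge 6$, a compact ANR $Z$ and $\eps>0$, there is a $\delta>0$ such that, for any $\delta$--equivalences $u\colon X\to Z$ and $v\colon Y\to Z$ from closed connected DDP homology $n$--manifolds, there is a homeomorphism $h\colon X\to Y$ with $d(vh,u)<\eps$. If $d(ux,vy)\le\delta$, one can also require $h(x)=y$.}

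For topological manifolds the $\alpha$--approximation theorem is due to Chapman and Ferry \cite{CF}. A resolvable DDP homology manifold is a manifold, by Edwards \cite{Edwards}. Both proofs start from the homeomorphisms supplied by Euclidean charts. In the non-resolvable case there are general position and embedding theorems (see Bryant \cite{Bryant} and Bryant--Mio \cite{BM}), and maps can be improved below the middle dimension (see Bryant--Ferry--Mio \cite{BFM}). Bryant and Ferry \cite{BF} have announced a construction of particular homogeneous non-resolvable examples; we know of no published proof, and do not use it. We do not treat dimension $5$, non-compact spaces, or the $s$--cobordism conjecture of \cite{BFMW0}.

The problem is to carry the theorem of \cite{BFM} through the middle dimension. Suppose that $f\colon X\to Y$ is well controlled except in one direction, which we call vertical. In Section~\ref{kernels} we represent the kernel of $f$ by a finite geometric chain complex. Suppose for simplicity that $n$ is odd. In Sections~\ref{embedding} and~\ref{expansion} we realize this whole complex by a compact ANR $P\subset X$, and change $f$ near $P$ so that $P$ goes to the bottom. This adds $P$ to every sublevel set of $X$, which then has the homology of the corresponding sublevel set of $Y$. Poincar\'e duality does the same for the superlevel sets, so $f$ has become controlled vertically. For even $n$ two such moves are needed. The loss of control in the other directions depends only on $n$ (Theorem~\ref{expand}).

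This is a relative of Browder's codimension one splitting theorem \cite{Browder}. In Section~\ref{squeezing} it yields a counterpart, for homology manifolds, of the improvement of control found in Chapman \cite{Chapman2} and, algebraically, in Pedersen--Yamasaki \cite{PY}. In the last section we pass to homeomorphisms by a back-and-forth argument, of the kind used by Bestvina \cite{Bestvina} for Menger manifolds.

\section{Control and general position}\label{gp}

In this section we fix the terminology and collect the consequences of the DDP that we need.

A \emph{closed homology $n$--manifold} is a compact ENR $X$ with $H_*(X,X-x)\cong H_*(\RR^n,\RR^n-0)$ for all $x$. It has dimension $n$, and satisfies Poincar\'e and Alexander duality with coefficients twisted by its orientation character. A space has the \emph{disjoint $m$--disks property} if any two maps of the disk $\DD^m$ into it can be approximated by maps with disjoint images. The DDP is the case $m=2$.

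\emph{Throughout the paper $n\ge6$, and $X$ and $Y$ denote closed connected homology $n$--manifolds with the DDP.} We put
\[
j=\lceil n/2\rceil,\qquad k=2j-n+1 .
\]
Thus $k=1$ for even $n$ and $k=2$ for odd $n$. In both cases $k\le j-2$ and $j\le n-3$. Products carry the maximum metric, and $I=[0,1]$.

A space \emph{over} a pseudometric space $B$ is a space with a control map to $B$. The \emph{size} of a subset is the diameter of its image in $B$. The size of a homotopy is the supremum of the sizes of its tracks.

\begin{definition}
Let $f\colon A\to A'$ be a map of compact ANRs, with $A'$ over $B$, and regard $A$ as over $B$ by means of $f$.
\begin{enumerate}
\item $f$ is an \emph{$r$--equivalence over $B$} if there are a map $g\colon A'\to A$ and homotopies $fg\simeq1$, $gf\simeq 1$ of size at most $r$.
\item $f$ is \emph{$(r,m)$--connected over $B$} if the following holds for each compact polyhedral pair $(T,T_0)$ of dimension at most $m$ and each map $a\colon T\to A'$. Every lift of $a|T_0$ to $A$ extends to a map $\tilde a\colon T\to A$ with $f\tilde a\simeq a$ rel $T_0$ by a homotopy of size at most $r$.
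\end{enumerate}
When $B$ is not mentioned, $B=A'$. The map $f$ is $UV^{m-1}$ if it is $(r,m)$--connected for every $r>0$.
\end{definition}

We use the following standard facts (see Lacher \cite{Lacher}). Composites of $UV^{m-1}$ maps are $UV^{m-1}$. If $f$ is $UV^{m-1}$, then $f^{-1}(U)\to U$ is $m$--connected for every open $U$. A map of compact ANRs is cell-like if and only if it is an $r$--equivalence for every $r>0$. A finite-dimensional cell-like image of a compact ENR is an ENR.

\begin{theorem}[Bryant--Ferry--Mio \cite{BFM}]\label{uv}
For each $m\ge2$ there is a constant $c_m$ with the following property. Let $A$ and $A'$ be compact connected ENRs, where $A$ has the disjoint $m$--disks property and $A'$ is over a metric space $B$. Then every map $A\to A'$ which is $(r,m)$--connected over $B$ is homotopic to a $UV^{m-1}$ map by a homotopy of size at most $c_mr$.
\end{theorem}

It is essential for us that $c_m$ depends only on $m$. The theorem applies to a pseudometric by passing to the metric quotient.

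A closed set $S\subset X$ is a \emph{$Z_m$--set} if every map of a compact $m$--dimensional polyhedron into $X$ can be approximated by maps missing $S$. The same then holds for $m$--dimensional compacta. An equivalent condition is that $(U,U-S)$ be $m$--connected for every open $U$. We call $Z_2$--sets \emph{tame}. By Baire's theorem, a closed set which is a countable union of tame sets is tame. A property of maps is \emph{generic} if it holds on a dense $G_\delta$ subset of the mapping space. A set of negative dimension is empty. The next lemma is essentially in Bryant \cite{Bryant}.

\begin{lemma}\label{general}
Let $S\subset X$ be tame of dimension at most $s$, and let $A$ be a compactum of dimension at most $a$, where $2\le a\le n-3$.
\begin{enumerate}
\item $S$ is a $Z_{n-s-1}$--set.
\item For generic $e\colon A\to X$, both $e^{-1}(S)$ and $e(A)\cap S$ have dimension at most $a+s-n$.
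\item For generic $e\colon A\to X$, the image $e(A)$ is tame and has dimension at most $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The pair $(U,U-S)$ is $2$--connected. By Alexander duality its homology with any local coefficients vanishes below degree $n-s$. Apply the Hurewicz theorem.

(2) If $a+s<n$ this follows from (1). Otherwise choose $F_\sigma$ sets $A'\subset A$ and $S'\subset S$, of dimensions at most $n-s-1$ and $n-a-1$, whose complements have dimension at most $a+s-n$. By (1), a generic $e$ satisfies $e(A')\cap S=\emptyset=e(A)\cap S'$.

(3) The DDP and Baire's theorem give a dense sequence of maps $\DD^2\to X$ which are embeddings with pairwise disjoint images. Each image is tame, so by (1) a generic $e(A)$ misses them all, and is therefore tame.

Choose a countable base of $X$ whose frontiers have dimension at most $n-1$ and meet each of these disks in dimension at most $1$. Repeat inside the frontiers, $a+1$ times in all. The union of the last frontiers is an $F_\sigma$ set of dimension at most $n-a-1$ which misses the disks, and its complement has dimension at most $a$. Its compact subsets are tame, so by (1) a generic $e(A)$ lies in the complement.
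\end{proof}

Applying the lemma to disjoint closed subsets of $A$, one after another, shows that a generic map is an embedding when $2a<n$. In particular $X$ has the disjoint $(j-1)$--disks property. Since $X$ is an ANR, the lemma also applies to maps prescribed on a closed subset $A_0$. The hypothesis and the conclusions then refer to the compact subsets of $A-A_0$.

The next lemma replaces a regular neighbourhood of $P$.

\begin{lemma}\label{finger}
Let $P\subset X$ be a compact ANR which is a $Z_m$--set, and put $\widehat X=X\times0\cup P\times I\subset X\times I$. For every $\gamma>0$ there are a homotopy $h_s\colon X\to X$ rel $P$ of size at most $\gamma$, with $h_0=1$, and a function $\mu\colon X\to I$, with $\mu|P=1$, such that
\begin{enumerate}
\item $\mu h_s\ge\mu-\gamma$ for all $s$;
\item $\iota=(h_1,\mu)$ maps $X$ into $\widehat X$, and $\iota\colon X\to\widehat X$ is $(\gamma,m)$--connected.
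\end{enumerate}
\end{lemma}

\begin{proof}
Write $P^r$ for the closed $r$--neighbourhood of $P$. For each $r>0$ there is an $r'>0$ such that every map of a compact $m$--dimensional polyhedron into $X$ can be moved off $P^{2r'}$ by a homotopy of size less than $r/10$ which does not move points outside $P^r$. Indeed, dominate $X$ very finely by a finite complex, move its $m$--skeleton off $P$ once and for all, and deform the given map into that skeleton. Then damp out the homotopy between distances $r/2$ and $r$ from $P$. We call this the \emph{$r$--move}.

Let $N$ be a large integer. Choose $h_s$ of size less than $1/N$ so that $h_1$ retracts a neighbourhood of $P$ to $P$. Choose $1/N>r_0>\dots>r_{N+1}>0$ with
\[
h_1(P^{r_0})\subset P,\qquad h_s(P^{r_{i+1}})\subset P^{r_i},\qquad r_{i+1}\le\min(r_i/10,\,r_i').
\]
Let $\mu$ be the piecewise linear function of the distance from $P$ which takes the value $i/N$ at $r_i$ for $0\le i\le N$, and is constant outside $[r_N,r_0]$. Then $\iota(X)\subset\widehat X$ and $\mu h_s\ge\mu-2/N$.

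Let $a\colon T\to\widehat X$ and a lift $\tilde a$ of $a|T_0$ be given. Use a thin regular neighbourhood of $T_0$ to run through the homotopy $(h_s\tilde a,\mu\tilde a)$. This replaces $a$ by a map $(b_1,b_2)\colon T\to X\times I$, within $2/N$ of $a$, such that $(b_1,b_2)=(\tilde a,\mu\tilde a)$ on $T_0$ and $\mu b_1\ge b_2-2/N$ everywhere. For $i=1,\dots,N$ in turn, apply the $r_i$--move to $b_1$, damped so that it is complete where $b_2\le(i-1)/N$ and stationary where $b_2\ge i/N$.

Consider a point with $(i-1)/N\le b_2<i/N$. It moves only from step $i$ on, and by less than $r_i/9$ in total. If $i<N$, step $i+1$ takes it off $P^{2r_{i+2}}$, and it ends outside $P^{r_{i+2}}$. If it lies in $T_0$, it starts outside $P^{r_i}$ and never moves. Points with $b_2=1$ do not move either. So the final map $b_1'$ extends $\tilde a$, is within $1/N$ of $b_1$, and satisfies $|\mu b_1'-b_2|\le4/N$. Thus $\iota b_1'$ is within $6/N$ of $a$ and agrees with it on $T_0$. Since $\widehat X$ is an ANR, this proves (2) for large $N$.
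\end{proof}

\section{Kernel complexes}\label{kernels}

In this section we describe the controlled kernel of a homotopy equivalence by a finite chain complex. The estimate we are aiming at involves a constant depending only on $n$. To avoid computing it, we work with sequences.

\begin{definition}
A metric space is \emph{$R$--contractible} if, for $r\le R$, each subset of diameter at most $r$ is null-homotopic within a subset of diameter at most $8r$.
\end{definition}

Consider a sequence of diagrams
\[
X\xrightarrow{\ f\ }Y\xrightarrow{\ p\ }B
\]
in which $f$ is a homotopy equivalence, $p$ is $UV^{j-2}$, and $(B,d)$ is an $R$--contractible compact ANR. The dimension $n$ is fixed, and $R\to\infty$ along the sequence. We suppress the index. Every object we construct is a sequence, of which finitely many terms may be discarded. A quantity is \emph{bounded} if it has a bound independent of the index. A map of spaces over $B$ is bounded if it commutes with the control maps up to bounded distance, and a homotopy is bounded if its size is.

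A space over $B$ is \emph{boundedly $m$--connected} if maps of spheres of dimension at most $m$ and of bounded size extend to disks of bounded size. By lifting from $B$ we see that $Y$ is boundedly $(j-2)$--connected. So is $X$, if $f$ is $UV^{j-2}$.

A \emph{geometric module} is a based free abelian group, each basis element being located at a point of $B$ (compare Ranicki--Yamasaki \cite{RY-K}; we do not need paths). A homomorphism is bounded if the distance from a basis element to the basis elements occurring in its image is bounded. We obtain an additive category, and a \emph{projective} module is an object of its idempotent completion. The chain complex of a space over $B$ is generated by the singular simplices of size at most $1$, each located at the image of its barycentre. After subdivision, bounded maps and homotopies induce bounded chain maps and chain homotopies.

Let $M$ be the mapping cylinder of $f$. The \emph{kernel} $K=K(f)$ is the chain complex of $(M,X)$ with degrees lowered by one. For open $U\subset B$, write $M_U$, $X_U$, $Y_U$ for the parts over $U$, and put
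\[
K_q(U)=H_{q+1}(M_U,X_U),\qquad K^q_c(U)=H_c^{q+1}(M_U,X_U).
\]
Since $f$ has degree one, Poincar\'e duality gives isomorphisms
\begin{equation}\label{PD}
K_q(U)\cong K_c^{n-q}(U)\tag{$*$}
\end{equation}
whenever $Y_U$ is oriented, compatibly with inclusions. As $p$ is an isomorphism on $\pi_1$, this applies if all loops in $U$ are null-homotopic in $B$. In particular it applies to the open balls $U_r(b)$ of bounded radius $r$.

We say that $K_q$ \emph{vanishes on balls} if for every bounded $r$ there is a bounded $r'$ such that $K_q(U_r(b))\to K_q(U_{r'}(b))$ is zero for all $b$. The same language will be used for $K^q_c$ and for other families of open sets.

\begin{lemma}\label{whitehead}
Suppose that $X$ is boundedly $1$--connected.
\begin{enumerate}
\item If $K_q$ vanishes on balls for $q<m$, then $f$ is $(r,m)$--connected over $B$ with $r$ bounded.
\item If $K_q$ vanishes on balls for $q\le n/2$, then $f$ is an $r$--equivalence over $B$ with $r$ bounded.
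\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use the eventual Hurewicz theorem (see Quinn \cite[Section 5]{Q1}). Suppose that each inclusion in a chain of pairs is trivial on $\pi_0$ and $\pi_1$ of both spaces, and on relative homology in degrees at most $m$. If the length of the chain exceeds a number depending only on $m$, the composite is trivial on relative homotopy in degrees at most $m$. Apply this to the pairs $(M_U,X_U)$ over concentric balls, and lift a finely triangulated polyhedron one skeleton at a time.

(2) By induction on the degree, the identity of $K$ is boundedly homotopic to a chain map which is zero in degrees $q\le n/2$. So $K_c^q$ vanishes on balls in these degrees. By \eqref{PD}, $K_q$ vanishes on balls in all degrees. Now apply (1), using the fact that $(M,X)$ is dominated with arbitrarily small error by polyhedral pairs of dimension $n+1$.
\end{proof}

Next we single out a vertical direction.

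\begin{definition}\label{admissible}
An \emph{$R$--admissible} control space consists of a metric space $Z$, two $R$--contractible compact ANRs $B\subset Z\times\RR$ and $D\subset Z$, and a finite union $J\subset\RR$ of compact intervals $J_i$ at mutual distances at least $R$, such that
\[
\Omega=D\times J\subset B.
\]
The coordinate $t\colon B\to\RR$ is the \emph{height}. The sets $\{z\}\times J_i\subset\Omega$ are the \emph{vertical segments}, and their lowest points form the \emph{bottom} of $\Omega$. We write $d'$ for the largest pseudometric on $B$ such that $d'\le d$ and every vertical segment has diameter zero.
\end{definition}

There is no bound on the lengths of the $J_i$. The $d'$--distance between two points is at least their distance in $Z$. It is also at least the length of the part of $\RR-J$ lying between their heights.

\emph{From here to the end of Section~\ref{expansion} we assume that $B$ is $R$--admissible, with $R\to\infty$, and that $f$ is an $r$--equivalence over $(B,d')$ with $r$ bounded.} The word ``bounded'' continues to refer to $d$, and we write ``$d'$--bounded'' for the weaker condition. Thus $K$ has a $d'$--bounded contraction; we say that it is \emph{$d'$--contractible}. A $d'$--bounded homomorphism of modules on $\Omega$ respects the pieces $D\times J_i$.

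A homomorphism, or a map of spaces over $B$, is \emph{descending} if it is $d'$--bounded and raises heights by at most a bounded amount. A homotopy is descending if all its stages are, with a common bound. \emph{Ascending} is defined by reversing the height. The \emph{lower} and \emph{upper sets} are
\begin{align*}
U_r^-(b)&=\{b' : d'(b,b')<r,\ t(b')<t(b)+r\},\\
U_r^+(b)&=\{b' : d'(b,b')<r,\ t(b')>t(b)-r\}.
\end{align*}
Their intersection is the ball $U_r(b)$, and their union is the $d'$--ball. For bounded $r$, a $d'$--ball either is a $d$--ball or lies within bounded distance of a vertical segment. Its loops are therefore null-homotopic in $B$, and \eqref{PD} applies to $U_r^\pm(b)$.

\begin{lemma}\label{onesided}
\begin{enumerate}
\item Suppose that $K$ is equivalent, by descending chain maps and homotopies, to a complex which is zero in degree $q$. Then $K_q$ vanishes on lower sets and $K_{n-q}$ vanishes on upper sets. The same holds with the height reversed.
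\item If $K_q$ vanishes on lower sets and on upper sets, then it vanishes on balls.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There is a descending $\Gamma$ with $\partial\Gamma+\Gamma\partial=1$ in degree $q$. It takes chains supported in a lower set to chains supported in a boundedly larger lower set. Its transpose does the same for cochains supported in upper sets. So $K_q$ vanishes on lower sets and $K_c^q$ vanishes on upper sets. Apply \eqref{PD}.

(2) Use the Mayer--Vietoris sequence of $U_r^-(b)$ and $U_r^+(b)$, and the vanishing of $K_{q+1}$ on $d'$--balls.
\end{proof}

\begin{proposition}\label{model}
Suppose that $f$ is $UV^{j-2}$.
\begin{enumerate}
\item $K$ is boundedly chain equivalent to a finitely generated geometric complex $C$ on $\Omega$, concentrated in degrees $j-1,j$ if $n$ is odd, and in degrees $j-1,j,j+1$ if $n$ is even.
\item If $n$ is even and $K_{j-1}$ vanishes on lower sets, then $\partial\colon C_{j+1}\to C_j$ has an ascending left inverse.
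\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\Gamma$ be a contraction of $K$ with $d'$--bound $r$. Let $\chi$ be the projection onto the simplices located at distance more than $r$ from $\Omega$. Then $\Gamma\chi$ is bounded, and $1-\partial\Gamma\chi-\Gamma\chi\partial$ takes its values in a bounded neighbourhood of $\Omega$. Compose this map with a fine domination of $(M,X)$ by a finite simplicial pair of dimension $n+1$. The composite factors through a subcomplex lying within bounded distance of $\Omega$, and we relocate its basis elements in $\Omega$. Thus $K$ is boundedly dominated by a finite geometric complex on $\Omega$.

In any additive category, a positive complex dominated by a finite complex in a full additive subcategory is equivalent to a finite complex in the idempotent completion of that subcategory (see Ranicki \cite{Ranicki}). So $K$ is boundedly equivalent to a finite projective complex $C$ on $\Omega$.

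We have $K_q(U)=0$ for $q\le j-2$ and all $U$. If the lowest degree $q$ of $C$ is at most $j-2$, it follows that $C_{q+1}\to C_q$ has a bounded right inverse, and $C_q$ can be cancelled. By \eqref{PD}, $K_c^q$ vanishes on balls for $q\ge n-j+2$, and the dual argument cancels these degrees. The remaining degrees are those in the statement.

To make $C$ free within this range of degrees, it suffices to show that its Euler class in the projective class group is zero. For a projective module $\Pi$ on $\Omega$, let $\Pi_i$ be the same module with each basis element lowered by $i$ along its vertical segment, stopping at the bottom. For some $N$, not necessarily bounded, $\Pi_N=\Pi_{N+1}$ lies on the bottom. The identity maps $\Pi_i\to\Pi_{i+1}$ give a bounded isomorphism
\[
\Pi\oplus(\Pi_1\oplus\dots\oplus\Pi_N)\cong(\Pi_1\oplus\dots\oplus\Pi_N)\oplus\Pi_N .
\]
So $\Pi$ and $\Pi_N$ have the same class. Since $C$ is $d'$--contractible, its even and odd parts are $d'$--boundedly isomorphic. They become boundedly isomorphic when moved to the bottom, and therefore have the same class.

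(2) By \eqref{PD}, $K_c^{j+1}$ vanishes on lower sets. Hence the dual of a basis element of $C_{j+1}$ located at $b$ is the coboundary of a cochain supported in $U^-_r(b)$, with $r$ bounded. These cochains are the coordinates of an ascending left inverse.
\end{proof}

\section{Embedding up to homotopy type}\label{embedding}

In this section we prove a controlled form, in $X$, of Stallings' theorem on embedding a complex up to homotopy type \cite{Stallings}. The double points of a generic map may be dense in its domain. We cone them off by a telescope of nerves, an idea familiar from the embedding of compacta in absolute retracts of one more dimension (compare Bothe \cite{Bothe}).

We assume that $f$ is $UV^{j-2}$, so that $X$ is boundedly $k$--connected. A space mapped to $X$ is regarded as over $B$ through $X$. Two maps $L\to X$ and $L'\to X$ are \emph{equivalent} if there is a bounded homotopy equivalence $L'\to L$ commuting with them up to bounded homotopy.

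\begin{lemma}\label{cone}
Let $1\le l\le k$, and let $e\colon L\to X$ be a map from a compact ENR which is boundedly $(l-1)$--connected. Suppose that $e$ has no triple points and that
\[
\Delta=\{(x,x') : x\ne x',\ e(x)=e(x')\}
\]
has dimension at most $l-1$. Then $e$ is equivalent to a map $e_1\colon L_1\to X$, where $L_1$ is a compact ENR containing $e(L)$, the restriction of $e_1$ to $e(L)$ is the inclusion, and $\dim(L_1-e(L))\le l+1$.
\end{lemma}

\begin{proof}
Embed $L$ in a Euclidean space so that any four distinct points are affinely independent; for example, follow any embedding by all monomials of degree at most three. Let $L^\sharp$ be the union of $L$ and the chords $[x,x']$ with $(x,x')\in\Delta$. It is compact, and the interiors of the chords are disjoint from each other and from $L$. The map $e$ extends to a map $e^\sharp\colon L^\sharp\to e(L)$ which collapses each chord. The space $W=L^\sharp-L$ is locally compact, of dimension at most $l$. By compactness, as a point of $W$ approaches $L$ its distance from the nearer end of its chord tends to zero.

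Choose locally finite covers $\U_1,\U_2,\dots$ of $W$ by relatively compact open sets, with nerves $N_i$ of dimension at most $l$, such that
\begin{itemize}
\item $\operatorname{diam}U\le2^{-i}\operatorname{dist}(U,L)$ for $U\in\U_i$, in the Euclidean metric;
\item $e^\sharp(U)$ has size at most $1$ for $U\in\U_1$;
\item the closure of each member of $\U_{i+1}$ lies in a chosen member of $\U_i$.
\end{itemize}
The choices define proper simplicial maps $N_{i+1}\to N_i$. Let $W'$ be the inverse limit. The carriers of the coordinates of a point of $W'$ determine a nested sequence of open sets in $W$, with exactly one common point. This defines a proper map $q\colon W'\to W$. The fibre over $w$ is the inverse limit of the simplices spanned by the members of $\U_i$ containing $w$, so $q$ is cell-like.

For each vertex $U$ of $N_1$, choose a point of $U$ and let $\rho(U)\in L$ be the nearer end of its chord. Since $L$ is an ANR and is boundedly $(l-1)$--connected, this extends to a map $\rho\colon N_1\to L$ under which the simplices have bounded size, and Euclidean diameters tending to zero at infinity.

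Attach the mapping cylinders of $N_1\leftarrow N_2\leftarrow\cdots$ successively to the end $N_1\times1$ of $N_1\times(0,1]$. Let $T^\circ$ be the inverse limit of the finite stages under the cylinder retractions. It is the disjoint union of $W'$ and a locally finite CW complex of dimension at most $l+1$. Write $\rho$ also for the composite $T^\circ\to N_1\to L$. Compactify $T^\circ$ to $T=T^\circ\cup L$ by declaring that a sequence leaving all compact subsets of $T^\circ$ converges to $x\in L$ when its image under $\rho$ does. In other words, $T$ is the union of the graph of $\rho$ and $\{\infty\}\times L$ in $(T^\circ\cup\{\infty\})\times L$.

Sliding down the cylinders gives a strong deformation retraction of $T$ to $L$ which preserves $\rho$. So $T$ is locally contractible at points of $L$. It is locally contractible at points of $W'$ because its deformations to the finite stages become arbitrarily small. Being finite-dimensional, $T$ is an ENR.

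The map $q$ extends by the identity to a cell-like map $q\colon L\cup W'\to L^\sharp$. Over $B$, the map $e^\sharp q$ is within bounded distance of $e\rho$. Extend it to a small neighbourhood of $L\cup W'$ in $T$. What remains lies in a finite complex of dimension at most $l+1$. Subdivide this finely, send the remaining vertices by $e\rho$, and extend over the cells using the bounded $l$--connectivity of $X$. We obtain a map $e_T\colon T\to X$ within bounded distance of $e\rho$. The deformation retraction shows that $e_T$ is equivalent to $e$.

Finally, form the quotient of $T$ by the fibres of $q$, and then collapse the chords. Both quotient maps are cell-like with finite-dimensional image. So the result $L_1$ is an ENR, and the map $e_1\colon L_1\to X$ induced by $e_T$ is equivalent to $e_T$. The image of $L\cup W'$ is $e(L)$, and its complement is the CW complex above.
\end{proof}

\begin{proposition}\label{stallings}
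Let $e\colon L\to X$ be a map from a compact ENR of dimension at most $j$ which is boundedly $(k-1)$--connected. Then $e$ is equivalent to the inclusion of a tame compact ANR $P\subset X$.
\end{proposition}

\begin{proof}
Let $A,A',A''$ be disjoint closed subsets of $L$. By Lemma~\ref{general} we can approximate $e$ so that $e(A)$ is tame of dimension at most $j$. Next we can arrange that $A'\cap e^{-1}e(A)$ and $e(A')\cap e(A)$ have dimension at most $2j-n=k-1$. Since $3j<2n$, we can then make $e(A'')$ miss $e(A')\cap e(A)$. The last condition is open, and the condition $\dim(A'\cap e^{-1}e(A))\le k-1$ defines a $G_\delta$ set. Letting $A,A',A''$ run through the closures of a countable base, we see that a generic $e$ satisfies the hypotheses of Lemma~\ref{cone} with $l=k$. Its image is tame, of dimension at most $j$.

Apply that lemma, and make $e_1$ generic rel $e(L)$. Its image is again tame of dimension at most $j$. Since $2(k+1)<n$, it is injective on $L_1-e(L)$. The points of $L_1-e(L)$ which it sends into $e(L)$ form a set of dimension at most $k+1+j-n$. This number is negative unless $n=7$, so for $n\ne7$ the map $e_1$ is an embedding.

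If $n=7$, the map $e_1$ has no triple points and its space of double points has dimension at most zero. Apply the lemma again, with $l=1$. The new part has dimension at most $2$, and $2+j<n$. So general position now gives an embedding with tame image.
\end{proof}

\section{Expansion of the control space}\label{expansion}

In this section we change $f$ so as to alter its kernel in a prescribed way, and then pass from control in $d'$ to control in $d$. We call a change from $f$ to $f'$ a \emph{move} if the two maps are $d'$--boundedly homotopic and $X$, with the new control map $pf'$, is boundedly $1$--connected. The standing assumptions of Section~\ref{kernels} persist under moves.

\begin{proposition}\label{push}
Suppose that $f$ is $UV^{j-2}$. Let $E$ be a finitely generated geometric complex on $\Omega$, in degrees $j-1$ and $j$, with bounded differential. Suppose that $E$ is $d'$--contractible, and let $\varphi\colon E\to K$ be a bounded chain map. Then there is a move to a map $f'$ such that $K(f')$ is equivalent to the mapping cone $\C(\varphi)$ by descending maps and homotopies.
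\end{proposition}

\begin{proof}
\emph{Step 1: realizing $\varphi$.} Choose a finite polyhedron with a $1$--equivalence to $D$; this exists by the triangulation of the Hilbert cube manifold $D\times Q$ (see Chapman \cite{Chapman}). Triangulate it by simplices of size at most $1$, let $G_0$ be the $k$--skeleton, and put $G=G_0\times J$. Then $G$ is boundedly $(k-1)$--connected and boundedly dense in $\Omega$. Since $\dim G\le j-1$ and $pf$ is $UV^{j-2}$, the map $G\to B$ has an approximate lift $e\colon G\to X$.

Let $U$ be a ball of bounded radius. The inclusion of $(M_U,X_U)$ in the pair over a boundedly larger ball lifts to the universal cover of a component. That cover is a $(j-1)$--connected pair of simply connected spaces. For such a pair the Hurewicz map is bijective in degree $j$ and, by homotopy excision, surjective in degree $j+1$. We may therefore use these properties for cycles and maps of bounded size.

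For each basis element $a$ of $E_{j-1}$ choose a nearby point of $G$. Represent the relative cycle $\varphi(a)$ by a map $(\DD^j,S^{j-1})\to(M,X)$ of bounded size based there. Attaching these disks and their boundary spheres to $G$ at the base points gives a pair $(A',L')$ and a map $(A',L')\to(M,X)$. After a bounded chain homotopy, $\varphi(a)$ is the chain of the corresponding disk.

For each basis element $b$ of $E_j$, join copies of these disks along paths in $G$ to obtain a map $\beta\colon(\DD^j_-,S^{j-1})\to(A',L')$ of bounded size representing $\partial b$. Its image in $(M,X)$ is null-homologous, by means of $\varphi(b)$. So it extends to a map $\DD^{j+1}\to M$ of bounded size taking the other hemisphere $\DD^j_+$ into $X$. The two null-homologies differ by a relative $(j+1)$--cycle of bounded size. By surjectivity in degree $j+1$, we may change the extension so that this cycle bounds a chain of bounded size. Attach $(\DD^{j+1},\DD^j_+)$ to $(A',L')$ along $\beta$.

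We obtain a finite CW pair $(A,L)$ and a map $(A,L)\to(M,X)$, whose restriction to $L$ we still call $e$. The relative cellular complex is the suspension of $E$, and the induced chain map is boundedly homotopic to $\varphi$. Hence
\begin{equation}\label{attach}
K(X\cup_eA\to Y)\simeq\C(\varphi)\quad\text{boundedly.}\tag{$**$}
\end{equation}
The complex $A$ has a bounded strong deformation retraction $\pi$ to $G$: collapse the $(j+1)$--cells from their free faces, and then contract the disks. The complex $L$ is obtained from $G$ by attaching cells of bounded size and of dimensions $j-1$ and $j$. So $L$ is boundedly $(k-1)$--connected. The cellular complex of $(L,G)$ is isomorphic to $E$.

\emph{Step 2: pushing to the bottom.} Let $\sigma_\tau$ be the semiflow on $G$ given on $G_0\times J_i$ by
\[
\sigma_\tau(z,c)=\bigl(z,\ \max(c-\tau|J_i|,\ \min J_i)\bigr).
\]
Let $\Phi\colon L\times I\to A$ be the deformation from the inclusion to $\pi|L$, followed by the homotopy $\sigma_\tau\pi$, $0\le\tau\le1$. Attach $L\times I$ to $X$ along $e\colon L\times0\to X$, and map the resulting space $\widehat X_L$ to $Y$ by the composite
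\[
\widehat X_L\xrightarrow{\ 1\cup\Phi\ }X\cup_eA\longrightarrow Y.
\]
This makes $\widehat X_L$ a space over $B$. Each track $\{x\}\times I$ is $d'$--bounded. Along it the height differs by a bounded amount from a non-increasing function.

The space $\widehat X_L$ is boundedly $1$--connected. Indeed, since $\sigma$ is a semiflow, $G\times I$ has a strong deformation retraction to $G\times0$ which preserves $\Phi$. So $X\cup_e(G\times I)$ is boundedly equivalent to $X$. After fine subdivision of $I$, the rest of $\widehat X_L$ consists of cells of bounded size and dimension at least $j-1\ge2$.

The map $\Phi\colon L\times I\to A$ is a descending chain equivalence. To see this, deform the source to $L\times1$ and the target to $\sigma_1(G)$, by descending homotopies. Both subspaces lie over the bottom, up to bounded distance. The map between them is $\sigma_1\pi$. It is a $d'$--bounded chain equivalence because $E$ is $d'$--contractible, and over the bottom this means a bounded chain equivalence. Since $\Phi$ is the identity on $L\times0$, the map $1\cup\Phi$ is also a descending chain equivalence. By \eqref{attach}, the kernel of $\widehat X_L\to Y$ is equivalent to $\C(\varphi)$ by descending maps and homotopies.

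\emph{Step 3: returning to $X$.} By Proposition~\ref{stallings} there are a tame compact ANR $P\subset X$, a bounded homotopy equivalence $\rho\colon P\to L$, and a bounded homotopy from the inclusion to $e\rho$. Map $\widehat X=X\times0\cup P\times I$ to $\widehat X_L$ by running through this homotopy and then through $\rho\times1$. Let $\hat f\colon\widehat X\to Y$ be the composite, and use it to control $\widehat X$. The map $\widehat X\to\widehat X_L$ is the usual homotopy equivalence between mapping cylinders of equivalent maps. It is a bounded equivalence, because $\sigma_\tau$ does not increase distances in $D\times J_i$. So the conclusions of Step 2 hold for $\hat f$.

Apply Lemma~\ref{finger} with $m=2$. Take $\gamma$ so small that subsets of $\widehat X$ of diameter at most $3\gamma$ have size at most $1$ over $B$. Put
\[
f'=\hat f\iota,
\]
and write $X'$ for $X$ with control map $pf'$. The homotopies $fh_s$ and $\hat f(h_1,s\mu)$ join $f$ to $f'$ and are $d'$--bounded. Since $\iota$ is $(\gamma,2)$--connected and $\widehat X$ is boundedly $1$--connected, $X'$ is boundedly $1$--connected.

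It remains to see that the control-preserving map $\iota\colon X'\to\widehat X$ is a descending homotopy equivalence. Its inverse is the projection $\mathrm{pr}\colon\widehat X\to X'$. Join the identity of $\widehat X$ to $\iota\circ\mathrm{pr}$ by the homotopy $(h_sx,\tau)$, followed by increasing $\tau$ to $\mu(x)$. This homotopy is descending, and hence so is $\mathrm{pr}$. The homotopy $h_s$ joins the identity of $X'$ to $\mathrm{pr}\circ\iota$. The first coordinate of $\iota h_s(x)$ is within $3\gamma$ of that of $\iota(x)$, and its second coordinate is at least $\mu(x)-\gamma$. So $h_s$ is descending too.
\end{proof}

The following form of the proposition allows long cells in the top degree.

\begin{corollary}\label{long}
Suppose that $f$ is $UV^{j-2}$, and let $C$ be any complex as in Proposition~\ref{model}(1). Let $F$ be a finitely generated geometric module on $\Omega$, and let $\alpha\colon F\to C_j$ be a descending homomorphism such that $\partial\alpha\colon F\to C_{j-1}$ has a $d'$--bounded inverse. Then there is a move after which the kernel is equivalent, by descending maps and homotopies, to the complex
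\[
(\partial\ \ \alpha)\colon C_{j+1}\oplus F\longrightarrow C_j
\]
in degrees $j+1$ and $j$. The same holds with ``ascending'' in place of ``descending''.
\end{corollary}

\begin{proof}
Let $E^0$ be the complex $\partial\alpha\colon F\to C_{j-1}$ in degrees $j$ and $j-1$. Map it to $C$ by $\varphi^0=(\alpha,1)$. Cancelling the two copies of $C_{j-1}$ in $\C(\varphi^0)$ gives the displayed complex. We subdivide $E^0$ to make it bounded.

Let $g$ be a basis element of $F$, located at $(z,c)\in D\times J_i$, and put $m=\lfloor c-\min J_i\rfloor$. Write $\alpha(g)=x_0+\dots+x_m$, with $x_l$ supported within bounded distance of $(z,c-l)$. Replace $g$ by generators $g_0,\dots,g_m$ of degree $j$ and $y_1,\dots,y_m$ of degree $j-1$, with $g_l$ and $y_l$ located at $(z,c-l)$. With $y_0=y_{m+1}=0$, put
\[
\partial g_l=\partial x_l+y_{l+1}-y_l,\qquad\varphi(g_l)=x_l,\qquad\varphi(y_l)=0,\qquad\varphi|C_{j-1}=1 .
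\]
Doing this for every $g$ gives a complex $E$ with bounded differential, and a bounded chain map $\varphi\colon E\to C$.

The rule $g\mapsto\sum g_l$ defines a descending chain map $E^0\to E$ whose composite with $\varphi$ is $\varphi^0$. It is split injective in each degree by descending maps. The quotient has generators $g_l,y_l$ with $l\ge1$, and the descending contraction $y_l\mapsto-(g_l+\dots+g_m)$. So $E^0\to E$ is a descending equivalence. In particular $E$ is $d'$--contractible, and Proposition~\ref{push} applies. For the last statement, reverse the height.
\end{proof}

We now state the main estimate. It concerns a single map, not a sequence.

\begin{theorem}\label{expand}
For each $n\ge6$ there is a constant $R\ge2$, depending only on $n$, with the following property. Let $B$ be $R$--admissible, and let $p\colon Y\to B$ be $UV^{j-2}$. Then every $1$--equivalence $f\colon X\to Y$ over $(B,d')$ is homotopic to an $R$--equivalence over $(B,d)$, by a homotopy of $d'$--size at most $R$.
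\end{theorem}

\begin{proof}
Otherwise there is a counterexample for every integer $R\ge2$, and these form a sequence of the kind we have been considering. To reach a contradiction it suffices to find a $d'$--bounded homotopy from $f$ to a bounded equivalence. By Lemmas~\ref{onesided} and~\ref{whitehead}(2), it is enough to end with a move after which the kernel has a descending or an ascending contraction.

Apply Theorem~\ref{uv} over $(B,d')$ to make $f$ a $UV^{j-2}$ map, and choose $C$ as in Proposition~\ref{model}. If $n$ is odd, then $C_{j+1}=0$, and Corollary~\ref{long} with $F=C_j$ and $\alpha=1$ finishes the proof.

Suppose that $n=2j$. Let $F$ be $C_{j-1}$ with each basis element relocated at the top of its vertical segment. A $d'$--bounded contraction of $C$ gives a descending map $\alpha\colon F\to C_j$ with $\partial\alpha=1$. Make the move of Corollary~\ref{long}. By Lemma~\ref{onesided}(1), the new $K_q$ vanishes on lower sets for $q\le j-1$, and on upper sets for $q\le j-2$. So it vanishes on balls for $q\le j-2$. By Lemma~\ref{whitehead}(1) and Theorem~\ref{uv}, now applied over $(B,d)$, a bounded homotopy makes $f$ a $UV^{j-2}$ map again. This changes $K$ by a bounded equivalence, so $K_{j-1}$ still vanishes on lower sets.

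Choose a new complex $C$ for this map. By Proposition~\ref{model}(2) there is an ascending $\rho\colon C_j\to C_{j+1}$ with $\rho\partial=1$. Add to $C$ the contractible complex $1\colon C_{j+1}\to C_{j+1}$, placed in degrees $j$ and $j-1$. Take $F=C_j$ and
\[
\alpha=(1-\partial\rho,\ \rho)\colon C_j\longrightarrow C_j\oplus C_{j+1}.
\]
The composite of $\alpha$ with the differential is $(\partial,\rho)\colon C_j\to C_{j-1}\oplus C_{j+1}$. This has a $d'$--bounded inverse, because $C$ is $d'$--contractible. After the ascending move of Corollary~\ref{long}, the kernel is equivalent to the two-term complex
\[
C_{j+1}\oplus C_j\longrightarrow C_j\oplus C_{j+1},\qquad (w,x)\longmapsto(\partial w+x-\partial\rho x,\ \rho x).
\]
This map has the ascending inverse $(x,w)\mapsto(\rho x,\ x-\partial\rho x+\partial w)$. So the kernel has an ascending contraction.
\end{proof}

\section{Squeezing}\label{squeezing}

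In this section we show that a sufficiently small equivalence can be made arbitrarily small. From now on $R$ is the constant of Theorem~\ref{expand}. First we need a supply of control spaces.

\begin{lemma}\label{metrics}
\begin{enumerate}
\item Every compact ANR has a compatible metric which is $r_0$--contractible for some $r_0>0$. The same $r_0$ serves for its products with cubes.
\item A union of faces of a rectangular box whose edges are longer than $r_0$ is $r_0$--contractible.
\item Every compact polyhedron is homeomorphic to a union of faces of a cube.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Call the space $Z$. Choose a base of symmetric neighbourhoods $V_i$ of the diagonal, with $V_0=Z\times Z$ and $V_{i+1}\circ V_{i+1}\circ V_{i+1}\subset V_i$. We can arrange that each set $V_{i+1}[z]$ is null-homotopic in a set $A$ with $A\times A\subset V_i$. The metrization lemma (see Kelley \cite[6.12]{Kelley}) gives a metric with $V_i\subset\{d<2^{-i}\}\subset V_{i-1}$. If $2^{-i-1}\le r<2^{-i}$ and $i\ge3$, a set of diameter at most $r$ is null-homotopic in a set of diameter at most $2^{-i+2}\le8r$.

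(2) A subset of diameter $r\le r_0$ lies in a product of intervals of lengths at most $r$. Each of these intervals contains at most one end of the corresponding edge. Choose a point of the product whose coordinates are these ends, where they exist. The intersection of the product with the union of faces is star-shaped about this point.

(3) For a simplicial complex with vertices $1,\dots,m$, take the points of $I^m$ whose largest coordinate is $1$ and whose support is a simplex.
\end{proof}

\begin{proposition}\label{product}
Let $D$ be an $r_0$--contractible compact ANR, and let $p\colon Y\to D\times I^l$ be $UV^{j-2}$. If $R^{l}\delta\le r_0$, then every $\delta$--equivalence $X\to Y$ over $D$ is homotopic to an $R^l\delta$--equivalence over $D\times I^l$, by a homotopy of size at most $R^{l+1}\delta$ over $D$.
\end{proposition}

\begin{proof}
For $l=1$, divide the metric by $\delta$ and apply Theorem~\ref{expand} with $B=\Omega=D\times I$. The homotopy has size at most $R\delta$ over $D$. For general $l$, repeat this $l$ times.
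\end{proof}

\begin{proposition}\label{squeeze}
Let $B$ be a union of faces of $I^m$. There are constants $\delta_0>0$ and $c$, depending only on $m$ and $n$, with the following property. If $p\colon Y\to B$ is $UV^{j-2}$, $\delta\le\delta_0$ and $\eta>0$, then every $\delta$--equivalence $f\colon X\to Y$ over $B$ is homotopic to an $\eta$--equivalence over $B$, by a homotopy of size at most $c\delta$.
\end{proposition}

\begin{proof}
Say that $f$ has \emph{control} $(\delta_1,\dots,\delta_m)$ if it is a $1$--equivalence for the metric $d_0$ obtained by multiplying the $i$th axis by $1/\delta_i$. Suppose that all $\delta_i<1/(8R^2)$, and let $0<\eta\le\delta_m/(2R)$. We claim that $f$ is homotopic to a map with control
\[
4R^2(\delta_1,\dots,\delta_{m-1},\eta),
\]
by a homotopy of size at most $12R^2\delta_i$ in the $i$th coordinate. The proposition follows by applying the claim to each coordinate in turn, with a sufficiently small $\eta$.

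Use the last coordinate as the height. The part of $B$ at heights strictly between $0$ and $1$ is $D\times(0,1)$, where $D$ is a union of faces of $I^{m-1}$, and $D\times I\subset B$. We may assume $D\neq\emptyset$, as otherwise all tracks have constant height. Divide $I$ into equal intervals of length between $2R\delta_m$ and $4R\delta_m$, and colour them alternately black and white.

First define $d_1$ by multiplying the $i$th axis by $1/(2\delta_i)$ for $i<m$, the white intervals by $1/(2\delta_m)$, and the black intervals by $1/(2\eta)$. Let $J$ be the union of the black intervals. By Lemma~\ref{metrics}(2) this makes $B$ an $R$--admissible space. Two points at $d_0$--distance at most $1$ have $d_1'$--distance at most $1$. Indeed, if their heights differ then one of them lies in $D\times I$. Moving that one vertically to the height of the other costs at most $1/2$, and the remaining horizontal distance is at most $1/2$. So Theorem~\ref{expand} makes $f$ an $R$--equivalence for $d_1$.

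Next define $d_2$ by multiplying the $i$th axis by $1/(4R\delta_i)$ for $i<m$, and the whole last axis by $1/(4R\eta)$. Let $J$ now be the union of the white intervals. The black intervals have $d_2$--length at least $R$, so $B$ is again $R$--admissible. As before, two points at $d_1$--distance at most $R$ have $d_2'$--distance at most $1$. Theorem~\ref{expand} makes $f$ an $R$--equivalence for $d_2$, which is the required control.

The two homotopies have sizes at most $2R\delta_i$ and $4R^2\delta_i$ in the $i$th coordinate, for $i<m$. In each of them, the heights covered by a track meet the complement of $J$ in total length at most that of one coloured interval. So the height varies by at most three such lengths, that is, by at most $12R\delta_m$. This proves the claim.
\end{proof}

To pass from a polyhedral control space to $Y$ itself we use three facts about the Hilbert cube $Q$. The product of a compact ANR with $Q$ is a $Q$--manifold, and a compact $Q$--manifold is homeomorphic to the product of a compact polyhedron with $Q$ (Edwards and Chapman; see \cite{Chapman}). For a compact $Q$--manifold $V$ and $\eps>0$, there is a $\delta>0$ such that every $\delta$--equivalence from a compact $Q$--manifold to $V$ is within $\eps$ of a homeomorphism (see Ferry \cite{Ferry}).

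\begin{theorem}\label{fine}
Let $Z$ be a compact metric ANR, and let $\eps>0$. There is a $\delta>0$, depending only on $n$, $Z$ and $\eps$, with the following property. If $u\colon X\to Z$ and $v\colon Y\to Z$ are $\delta$--equivalences, then for every $\eta>0$ there is an $\eta$--equivalence $f\colon X\to Y$ with $d(vf,u)<\eps$.
\end{theorem}

\begin{proof}
The statement does not depend on the metric, so we may assume that $Z$ is $r_0$--contractible. Put $V=Z\times Q$. Fix a homeomorphism $V\cong B\times Q$, where $B$ is a union of faces of a cube. Absorb finitely many factors of $Q$ into $B$ so that, for some $\beta>0$, subsets of $V$ of size at most $\beta$ over $B$ have size less than $\eps/4$ over $Z$.

With the constants of Proposition~\ref{squeeze}, choose $\delta_1\le\delta_0$ so that $(c+1)\delta_1\le\beta$. Choose $l$ and $\delta_2$ so that subsets of $V$ of size at most $\delta_2$ over $Z\times I^l$ have size at most $\delta_1$ over $B$. Choose $\delta_3$ with $R^{l+1}\delta_3\le\min(\delta_2,r_0,\eps/4)$. Finally take $\delta\le\delta_3/20$ so small that, for any $\delta$--equivalence $v$, the map $v\times1_Q$ is within $\delta_3/10$ of a homeomorphism $\theta\colon Y\times Q\to V$.

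Now let $u$, $v$ and $\eta$ be given, and fix $\theta$. There are $UV^{j-2}$ maps $q\colon Y\to Y\times Q$ whose first coordinate is arbitrarily close to the identity. To construct one, start from $q_0=1_Y$. If $q_i\colon Y\to Y\times I^i$ is $UV^{j-2}$, then $(q_i,0)\colon Y\to Y\times I^{i+1}$ is $(r,j-1)$--connected over $Y\times I^i$ for every $r>0$. By Theorem~\ref{uv} it is homotopic to a $UV^{j-2}$ map $q_{i+1}$, by a homotopy which is as small as we like over $Y\times I^i$. With summable choices the $q_i$ converge, and the limit is $(r,j-1)$--connected for every $r>0$.

Choose $q$ so that its first coordinate is within $\eta/3$ of the identity, and so that the $Z$--coordinate of the $UV^{j-2}$ map
\[
p=\theta q\colon Y\to V
\]
is within $\delta_3/5$ of $v$. All control maps below are projections of $p$.

Let $f$ be the composite of $u$ with a $\delta$--inverse of $v$. Then $d(vf,u)\le\delta$, and $f$ is an $8\delta$--equivalence with respect to $v$. So it is a $\delta_3$--equivalence over $Z$ with respect to $p$. Proposition~\ref{product} changes it to a $\delta_2$--equivalence over $Z\times I^l$, by a homotopy of size at most $\eps/4$ over $Z$. It is now a $\delta_1$--equivalence over $B$.

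Choose $l'$ and $\delta_4$ so that subsets of $V$ of size at most $\delta_4$ over $B\times I^{l'}$ are carried by $\theta^{-1}$ to sets of size at most $\eta/3$ over $Y$. By Proposition~\ref{squeeze}, make $f$ an $\eta'$--equivalence over $B$, where $R^{l'+1}\eta'\le\min(\delta_4,\delta_1,1/2)$. By Proposition~\ref{product}, make it a $\delta_4$--equivalence over $B\times I^{l'}$. It is then an $\eta$--equivalence over $Y$, by the choice of $q$. The last two homotopies have total size at most $(c+1)\delta_1$ over $B$, hence less than $\eps/4$ over $Z$. Therefore the final map satisfies $d(vf,u)\le\eps/2+2\delta_3/5+\delta<\eps$.
\end{proof}

\section{Approximation by homeomorphisms}\label{homeo}

We now turn the fine equivalences of Theorem~\ref{fine} into homeomorphisms, and give the applications. The first lemma lets us keep track of a base point.

\begin{lemma}\label{arc}
Let $\omega$ be a path in $Y$ from $y'$ to $y$, and let $\eta>0$. There is an $\eta$--equivalence $\kappa\colon Y\to Y$ with $\kappa(y')=y$ such that, for every $w\in Y$, either $d(w,\kappa w)\le\eta$ or both $w$ and $\kappa w$ lie within $\eta$ of the image of $\omega$.
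\end{lemma}

\begin{proof}
We may assume $y'\ne y$. Points are tame, by the DDP. So by Lemma~\ref{general} we can approximate $\omega$ rel its ends by a tame arc $P$, and $P$ is a $Z_{n-2}$--set. Identify $P$ with $I$, so that $y=0$ and $y'=1$. The retraction $\widehat Y=Y\times0\cup P\times I\to Y$ given on $P\times I$ by $(s,\tau)\mapsto(1-\tau)s$ is cell-like. Let $\kappa$ be its composite with the map $\iota$ of Lemma~\ref{finger}, for $m=n-2$ and small $\gamma$. Then $\kappa$ is homotopic to the identity, takes $y'$ to $y$, and moves points as stated. It is $(r,n-2)$--connected, where $r\to0$ as $\gamma\to0$.

Let $\gamma$ run through a sequence tending to zero. Take $B=Y$, with a metric from Lemma~\ref{metrics}(1) divided by the corresponding $r$. The source of $\kappa$ is then boundedly $1$--connected, and $K_q$ vanishes on balls for $q\le n-3$. Since $n-3\ge n/2$, Lemma~\ref{whitehead}(2) shows that $\kappa$ is an $\eta$--equivalence for small $\gamma$.
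\end{proof}

\begin{proposition}\label{CE}
In Theorem~\ref{fine}, after decreasing $\delta$, the map $f$ can be taken to be cell-like. If $x\in X$ and $y\in Y$ satisfy $d(ux,vy)\le\delta$, we can also require $f(x)=y$.
\end{proposition}

\begin{proof}
Start with a sufficiently fine equivalence $f_1$ given by Theorem~\ref{fine}. Apply the theorem repeatedly with $Z=Y$, $v=1$ and $u=f_i$. This gives $\eta_i$--equivalences $f_i$, with $\eta_i\to0$ and with $\sum d(f_i,f_{i+1})$ as small as we like. The limit is an $r$--equivalence for every $r>0$, so it is cell-like. This proves the first statement.

Apply the first statement with a much smaller $\eps$. Then $vf(x)$ is close to $v(y)$. Since $Z$ is uniformly locally path-connected and $v$ is a $\delta$--equivalence, there is a path from $f(x)$ to $y$ which is small over $Z$. Let $\kappa$ be given by Lemma~\ref{arc} for this path. Since $f$ is cell-like, $\kappa f$ is a $2\eta$--equivalence. It takes $x$ to $y$, and $d(v\kappa f,u)<\eps$ for small $\eta$. So Theorem~\ref{fine} holds with the additional conclusion $f(x)=y$. Repeat the limit argument using this form of the theorem.
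\end{proof}

\begin{theorem}\label{main}
Let $n\ge6$, let $Z$ be a compact metric ANR, and let $\eps>0$. There is a $\delta>0$ with the following property. If $X$ and $Y$ are closed connected homology $n$--manifolds with the DDP, and $u\colon X\to Z$ and $v\colon Y\to Z$ are $\delta$--equivalences, then there is a homeomorphism $h\colon X\to Y$ with $d(vh,u)<\eps$. Given $x\in X$ and $y\in Y$ with $d(ux,vy)\le\delta$, it can be chosen with $h(x)=y$.
\end{theorem}

\begin{proof}
Such points $x$ and $y$ always exist, so fix them. Let $\mathcal E$ be the space of cell-like maps $X\to Y$ taking $x$ to $y$. It is closed in the space of all maps, hence complete. By Proposition~\ref{CE}, the open subset of $\mathcal E$ defined by $d(vf,u)<\eps$ is non-empty. So it suffices to show that homeomorphisms are dense in $\mathcal E$. For $\gamma>0$, the maps whose point-inverses all have diameter less than $\gamma$ form an open subset of $\mathcal E$. By Baire's theorem, it is enough to show that this subset is dense.

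Let $f\in\mathcal E$ and $\eps'>0$. Apply Proposition~\ref{CE} to the cell-like maps $1\colon Y\to Y$ and $f\colon X\to Y$. It gives a cell-like map $g\colon Y\to X$ with $g(y)=x$ and $d(fg,1_Y)<\eps'$. Apply it again to $1\colon X\to X$ and $g\colon Y\to X$. It gives $f'\in\mathcal E$ with $gf'$ as close to $1_X$ as we like. If $d(gf',1_X)<\gamma/2$, the point-inverses of $f'$ have diameter less than $\gamma$. If $gf'$ is close enough to $1_X$, we also have
\[
d(f',f)\le d(f',fgf')+d(fgf',f)<2\eps'.\qedhere
\]
\end{proof}

\begin{corollary}\label{alpha}
Let $n\ge6$, and let $Y$ be a closed connected homology $n$--manifold with the DDP.
\begin{enumerate}
\item For every $\eps>0$ there is a $\delta>0$ such that every $\delta$--equivalence from a closed DDP homology $n$--manifold to $Y$ is within $\eps$ of a homeomorphism.
\item Every cell-like map from a closed DDP homology $n$--manifold to $Y$ is a uniform limit of homeomorphisms.
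\item If $Y$ and another closed DDP homology $n$--manifold have cell-like maps onto the same ANR, then they are homeomorphic.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take $Z=Y$ and $v=1$ in Theorem~\ref{main}. Statements (2) and (3) follow from (1) and from the theorem, since a cell-like map of compact ANRs is a $\delta$--equivalence for every $\delta$.
\end{proof}

\begin{corollary}
For each $n\ge6$ there are only countably many closed homology $n$--manifolds with the DDP, up to homeomorphism.
\end{corollary}

\begin{proof}
It suffices to count the connected ones. Each is a retract of one of countably many compact polyhedra $N$. Consider the separable metric space of retractions $r\colon N\to N$ whose image is such a homology manifold. If $r'$ is close enough to $r$, then $r\colon r'(N)\to r(N)$ is a $\delta$--equivalence, with inverse $r'$. By Corollary~\ref{alpha}(1), the homeomorphism type of the image is a locally constant function on this space.
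\end{proof}

Finally we prove the homogeneity conjecture of \cite{BFMW0} for closed homology manifolds of dimension at least $6$.

\begin{theorem}\label{homog}
Let $X$ be a closed connected homology $n$--manifold with the DDP, where $n\ge6$. For any $x,y\in X$ there is a homeomorphism of $X$ taking $x$ to $y$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{main} with $Y=Z=X$ and $u=v=1$. It gives a $\delta>0$ such that any two points at distance at most $\delta$ lie in the same orbit of the homeomorphism group. The orbits are therefore open, and $X$ is connected.
\end{proof}

\begin{remark}
For every $n\ge6$ there are non-resolvable closed homology $n$--manifolds homotopy equivalent to $S^n$ \cite{BFMW}, and each is the cell-like image of one with the DDP \cite{BFMW2}. Their Spivak fibrations are stably trivial, so the difficulty with bundle reductions found by Hebestreit, Land, Weiss and Winges \cite{HLWW} does not arise. By Corollary~\ref{alpha}(3) these desingularizations are unique up to homeomorphism. By Theorem~\ref{homog} all of them are homogeneous ENRs which are not manifolds, that is, counterexamples to the Bing--Borsuk conjecture.
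\end{remark}

\end{document}
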